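\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{ass}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\bn}{\mathbf{n}}
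\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{\textbf{\Large Absence of crystalline order for particles in a smooth Gaussian potential in dimension $d\le 4$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For Lennard-Jones particles or hard spheres in $\R^d$, $d\le4$, placed in an arbitrarily small multiple of the Bargmann--Fock field, we prove that almost surely no Gibbs measure has a Bragg peak. In the Lennard-Jones case the same is true of all ground states. This establishes Larkin's prediction that weak quenched disorder destroys crystalline long-range order. The Fourier coefficients of the density in a box of size $L$ are bounded by a negative power of $L$ if $d\le3$, and of $\log L$ if $d=4$. The results extend to a class of superstable interactions and smooth Gaussian fields and, in Mermin's formulation, to bosons and fermions. The proof deforms space and moves the white noise that generates the potential together with the particles.
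\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Consider identical particles in $\R^d$ that interact through a pair potential and are placed in a weak, frozen, stationary random potential $V$. Can they form a crystal? When $V=0$, thermal fluctuations forbid this in dimension $d\le2$. This goes back to Mermin \cite{Mer}. It was proved for general Gibbs measures by Fr\"ohlich and Pfister \cite{FP}, and by Richthammer \cite{Ric} in the presence of a hard core. Crystals are expected to exist for $d\ge3$, and at zero temperature they are known to exist for some planar models \cite{The}. In 1970, Larkin \cite{Lar} predicted that an arbitrarily weak random potential destroys the positional long-range order of a three-dimensional crystal. His argument, like the later one of Imry and Ma \cite{IM} for magnets, applies up to $d=4$. It is the starting point of the physical theory of pinned vortex lattices and charge density waves, see \cite{GLD}.

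\medskip

The magnetic counterpart is a theorem. Aizenman and Wehr \cite{AW} proved that a random field removes the spontaneous magnetization of lattice spin systems with a continuous symmetry when $d\le 4$. This was extended to quantum spins in \cite{AGL} and made quantitative by Dario, Harel and Peled \cite{DHP}, who also treated elastic surfaces subject to random linear forces \cite{DHP2}. In all these works the sites are fixed and the symmetry acts on an internal variable. For particles, the symmetry is the translation of space itself, and we know of no earlier proof of Larkin's prediction. We give one here, beginning with the two standard models of freezing.

\subsection{Absence of Bragg peaks for Lennard-Jones particles and hard spheres}\label{ssec:lj}

For $z\in\Z^d$ and $L\in\N$, define the \emph{cell} $C_z:=z+[0,1)^d$ and the \emph{box} $\Lambda_L:=[-L,L)^d$. A configuration is a locally finite set $\omega\subset\R^d$, and $n_z:=|\omega\cap C_z|$. As in \cite{Rue}, $\omega$ is called \emph{tempered} if
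\[
\Theta(\omega):=\sup_{L\ge1}L^{-d}\sum_{z\in\Lambda_L\cap\Z^d}n_z^2<\infty.
\]
Given a pair potential $\phi$, a chemical potential $\mu\in\R$ and a function $U$, we set, for finite $\omega$,
\[
H(\omega):=\sum_{\{x,y\}\subset\omega}\phi(x-y)-\mu|\omega|,\qquad U[\omega]:=\sum_{x\in\omega}U(x).
\]
Let $\lambda_\Lambda$ be the measure on finite subsets of a box $\Lambda$ whose $N$-particle part is $dx_1\cdots dx_N/N!$. For $\beta\in(0,\infty)$, the \emph{Gibbs distribution} $\langle\cdot\rangle_{\Lambda,U}$ is the probability measure proportional to $e^{-\beta(H(\omega)+U[\omega])}\lambda_\Lambda(d\omega)$.

Write $U^\omega_\Lambda(x):=\sum_{y\in\omega\setminus\Lambda}\phi(x-y)$. A \emph{Gibbs measure} in the potential $V$ is a probability measure on tempered configurations under which, for every box $\Lambda$, the conditional law of $\omega\cap\Lambda$ given $\omega\setminus\Lambda$ is the Gibbs distribution with potential $V+U^\omega_\Lambda$. A \emph{ground state} is a tempered $\omega$ such that, for every box $\Lambda$, the set $\omega\cap\Lambda$ minimizes $H+(V+U_\Lambda^\omega)[\,\cdot\,]$ among finite subsets of $\Lambda$. A Gibbs measure at $\beta=\infty$ means a probability measure carried by ground states.

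\medskip

Crystalline order is detected by the Fourier coefficients of the density,
\[
\widehat\rho_L(k):=L^{-d}\sum_{x\in\omega\cap\Lambda_L}e^{ik\cdot x}.
\]
We say that $\omega$ has a \emph{Bragg peak} at $k\ne0$ if $\limsup_L|\widehat\rho_L(k)|>0$. A lattice has Bragg peaks, and it keeps some of them if its points are slightly displaced and a small density of defects is introduced.

The Lennard-Jones potential is $\phi(x)=|x|^{-12}-|x|^{-6}$. For hard spheres, $\phi(x)=+\infty$ if $|x|<1$ and $\phi(x)=0$ otherwise. The Bargmann--Fock field $f$ is the smooth centered Gaussian field with covariance $e^{-|x-y|^2/2}$.

\begin{theorem}\label{thm:lj}
Let $d\le4$, $\mu\in\R$ and $V=\sigma f$ with $\sigma>0$. Consider Lennard-Jones particles at $\beta\in(0,\infty]$, or hard spheres at $\beta\in(0,\infty)$. For almost every $V$, every Gibbs measure is carried by configurations that have no Bragg peak.
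\end{theorem}

The exceptional set of potentials depends neither on the Gibbs measure nor on $k$. So the boundary conditions, and the orientation and spacing of a would-be crystal, are allowed to depend on the disorder.

\subsection{Extension to a family of interactions and Gaussian fields}\label{ssec:general}

From now on $d\le 4$ and $V:=q\star W$, where $W$ is a white noise on $\R^d$ and $q$ is a real Schwartz function. The choice $q(x)=\sigma(2/\pi)^{d/4}e^{-|x|^2}$ gives $\sigma f$. We write $\Pro$ and $\E$ for probability and expectation with respect to $W$. We set $\widehat q(k):=\int q(x)e^{-ik\cdot x}dx$ and fix a compact set
\[
\calK\subset\{k\in\R^d: k\ne0,\ \widehat q(k)\ne0\}.
\]

\begin{ass}\label{ass}
We call $\phi$ \emph{soft} if it is even, continuous on $\R^d\setminus\{0\}$, and there are $\kappa\in(0,1)$ and $c,C>0$ such that, with $\zeta(x):=(1+|x|)^{-d-\kappa}$ and $\psi:=\max(\phi,0)+\zeta$,
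\begin{itemize}[noitemsep]
\item (superstability) $\sum_{\{x,y\}\subset\omega}\phi(x-y)\ge c\sum_zn_z^2-C|\omega|$ for every finite $\omega$;
\item (decay) $\phi\ge-C\zeta$ everywhere, and $\phi(x)\le C\zeta(x)$ for $|x|\ge1$;
\item (regularity) $\phi(x+y)+\phi(x-y)-2\phi(x)\le C\psi(x)|y|^2/|x|^2$ for $|y|\le|x|/2$.
\end{itemize}
\end{ass}

The Lennard-Jones potential is soft for $d\le4$: its superstability is classical \cite{Rue}, and the last condition follows from Taylor's formula. Other examples are $|x|^{-p}$ with $p>d$, the Yukawa potential and the Gaussian core potential. For hard spheres we put $\kappa:=1/2$ and $\psi:=0$. All our rates are expressed through
\[
\varrho(h):=\begin{cases}h^{(4-d)/(4+d)}&\text{if }d\le3,\\ (\log(1/h))^{-1/4}&\text{if }d=4.\end{cases}
\]

\begin{theorem}\label{thm:main}
Consider a soft potential at $\beta\in(0,\infty]$, or hard spheres at $\beta\in(0,\infty)$. There exists $C>0$ such that, for almost every $V$, every Gibbs measure $\nu$ and $\nu$-almost every $\omega$,
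\[
\sup_{k\in\calK}|\widehat\rho_L(k)|\le C\varrho(L^{-\kappa/8})\qquad\text{for all large }L.
\]
\end{theorem}

Theorem \ref{thm:lj} follows by exhausting $\R^d\setminus\{0\}$ with compact sets, since $\widehat q>0$ in that case.

\medskip

We deduce Theorem \ref{thm:main} from a finite-volume statement. As in \cite{Mer}, one favours a crystal by a weak periodic potential and asks whether a density wave survives as this potential is removed. Given $L$, $k\in\calK$ and $\theta\in\R$, let
\[
e(x):=\cos(k\cdot x+\theta)\one_{\Lambda_L}(x).
\]

\begin{theorem}\label{thm:response}
Let $\beta_0>0$. Consider a soft potential at $\beta\in[\beta_0,\infty)$, or hard spheres at $\beta=\beta_0$. There exist $C,h_0>0$, independent of $\beta$, such that for all $h\in(0,h_0]$, $L\ge h^{-2}$, $k\in\calK$, $\theta\in\R$ and every box $\Lambda_L\subset\Lambda\subset\Lambda_{2L}$,
\[
L^{-d}\,\E\langle e[\omega]\rangle_{\Lambda,V-he}\le C\varrho(h).
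\]
\end{theorem}

\begin{theorem}\label{thm:quantum}
For soft potentials, Theorem \ref{thm:response} also holds for bosons and for fermions, with constants that are again uniform as $\beta\to\infty$.
\end{theorem}

The quantum model is defined in Section \ref{sec:quantum}.

\begin{remark}
For spin systems, the bounds of \cite{DHP} are negative powers of $L$ for $d\le3$ and of $\log\log L$ for $d=4$. In dimension three, the Bragg glass theory \cite{GLD} predicts algebraic decay at weak disorder and low temperature. So the form of our bound should be correct there, although our exponent is not meant to be optimal. We prove nothing about orientational order or about $d\ge5$. Nor do we discuss the existence of infinite-volume states, which plays no role in the proofs.
\end{remark}

We use the Gaussian nature of $V$ to absorb a small periodic potential into the noise. We expect that it is not essential.

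\begin{conjecture}
Theorem \ref{thm:lj} holds when $V$ is a sum of identical Gaussian bumps centered at the points of a Poisson process.
\end{conjecture}

\subsection{Strategy of the proof}

Suppose that the particles carry a density wave $m\cos(k\cdot x+\theta)$. We probe it with a potential $g\approx-s\sin(k\cdot x+\theta)$ in a ball of radius $\ell$. Let $\Phi(t)$ be the mean pressure after $tg$ has been added. Up to constants and small errors, we show that
\begin{equation}\label{eq:intro}
sm\ell^d-\ell^{d-2}\lesssim\Phi''(0)\lesssim s^2\ell^{3d/2}.
\end{equation}
For $d\le3$, optimizing over $s$ and $\ell$ forces $m$ to be small.

\medskip

\textbf{The upper bound.} The probe is a Cameron--Martin shift of the noise, of norm about $s\ell^{d/2}$. So $\Phi''(0)$ is a correlation between the density and one Gaussian variable, and the Cauchy--Schwarz inequality bounds it. This is the mechanism of the Schwartz--Soffer inequality \cite{SS} for random-field magnets.

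\medskip

\textbf{Deforming the medium.} The lower bound says that the crystal follows the probe by sliding, at an elastic cost $\ell^{d-2}$. If we only moved the particles, as in \cite{Mer,FP}, each of them would be dragged across the potential, and the cost would be of order $\ell^d$. We use instead an idea of Duminil-Copin, Rivera, Rodriguez and Vanneuville \cite[Section~3]{DRRV}, who introduced it to show that excursion clusters of Gaussian fields are not confined to slabs. They deform the ambient space and transport the \emph{white noise} along the deformation. The resulting field has exactly the law of $V$, and in the deformed coordinates it differs from $V$ by an amount proportional to the strain, however large the displacement.

In \cite{DRRV}, the deformations are chosen so close to isometries that this error is negligible. Ours have strain $1/\ell$, which is too large. We therefore apply a deformation and its opposite, as Pfister did in \cite{Pfi}, and couple both to the same noise. The terms of first order then cancel in the interaction and in the disorder at once. This step replaces the simultaneous rotation of spins and fields in \cite{AW,DHP}.

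\medskip

\textbf{Dimension four.} Here \eqref{eq:intro} is borderline. The Gaussian variables attached to different dyadic scales are nearly orthogonal, so the upper bound cannot be attained at all of them. A multiscale argument is also used at this point in \cite{DHP}.

\medskip

\textbf{Hard spheres.} Following Richthammer \cite{Ric} (see also \cite{MP}), we move nearly touching particles together. Since $\Phi''(0)$ involves only infinitesimal deformations, a simple version of this construction is enough.

\medskip

\textbf{Organization of the paper.} Section \ref{sec:prelim} collects a priori bounds. Section \ref{sec:deform} contains the deformation argument. Theorems \ref{thm:response}, \ref{thm:main} and \ref{thm:quantum} are proved in Sections \ref{sec:response}, \ref{sec:gibbs} and \ref{sec:quantum} respectively. Two standard Gaussian estimates are proved in the appendix.

\section{Notations and preliminary properties}\label{sec:prelim}

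We take $\beta\in[\beta_0,\infty)$ unless $\beta=\infty$ is mentioned, with $\beta=\beta_0$ for hard spheres. The constants $c,C$ depend only on $d,\phi,\mu,q,\calK$ and $\beta_0$. We write $B(x,r)$ for an open ball and $\|\cdot\|_p$ for the norm of $L^p(\Pro)$.

\subsection{The pressure}

For a box $\Lambda$, let
\[
P_\Lambda(U):=\frac1\beta\log\int e^{-\beta(H(\omega)+U[\omega])}\lambda_\Lambda(d\omega),
\]
and let $P_\Lambda(U):=-\inf_{\omega\subset\Lambda}(H(\omega)+U[\omega])$ if $\beta=\infty$. This quantity is non-increasing in $U$ and non-decreasing in $\Lambda$. It is non-negative, because of the empty configuration.

We call $U$ \emph{regular} if it is bounded on $\Lambda$ and its restriction to each cell is continuous. If $\phi$ is soft and $U$ is regular, then $P_\Lambda(U)$ converges to its value at $\beta=\infty$ as $\beta\to\infty$. Indeed, particles can be perturbed inside their half-open cells, so the infimum is also an essential infimum.

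For regular $U$ and $U'$, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
P_\Lambda(U')\ge P_\Lambda(U)-\langle(U'-U)[\omega]\rangle_{\Lambda,U}.
\end{equation}

\subsection{A priori bounds}

Set
\[
\calN(\omega):=\sum_zn_z^2+\sum_{\{x,y\}\subset\omega}\psi(x-y),\qquad\|U\|_\Lambda^2:=\sum_{z\in\Lambda\cap\Z^d}\sup_{C_z}U^2,
\]
so that $|U[\omega]|\le\|U\|_\Lambda\calN(\omega)^{1/2}$ for $\omega\subset\Lambda$. There is $a>0$ such that
\begin{equation}\label{eq:coercive}
H(\omega)\ge2a\calN(\omega)-C|\Lambda|\qquad\text{for all finite }\omega\subset\Lambda.
\end{equation}
For hard spheres this is clear, as $n_z\le C$ whenever $H<\infty$. In the soft case, superstability gives $\sum_zn_z^2\le C(H+C|\Lambda|)$. Moreover $\psi\le\phi+C\zeta$ and $\sum_{\{x,y\}}\zeta(x-y)\le C\sum_zn_z^2$, so that $\calN\le H+C\sum_zn_z^2$.

\begin{lemma}\label{lem:apriori}
For all regular $U,U'$,
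\begin{gather*}
P_\Lambda(U)+\langle\calN\rangle_{\Lambda,U}\le C(|\Lambda|+\|U\|_\Lambda^2),\\
|P_\Lambda(U)-P_\Lambda(U')|\le C\|U-U'\|_\Lambda\big(|\Lambda|^{1/2}+\|U\|_\Lambda+\|U'\|_\Lambda\big).
\end{gather*}
In the soft case, the bounds on $P_\Lambda$ also hold for $\beta=\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:coercive}, $H+U[\omega]-a\calN\ge-C(|\Lambda|+\|U\|^2_\Lambda)$. The total mass of $\lambda_\Lambda$ is $e^{|\Lambda|}$, so
\[
P_\Lambda(U)+a\langle\calN\rangle_{\Lambda,U}\le\frac1\beta\log\int e^{-\beta(H+U[\omega]-a\calN)}d\lambda_\Lambda\le C(|\Lambda|+\|U\|_\Lambda^2).
\]
The second bound follows from the first and from \eqref{eq:jensen}, used in both directions. Finally let $\beta\to\infty$.
\end{proof}

By Lemma \ref{lem:sup}, $\|V\|_\Lambda$ has $L^p(\Pro)$-norm at most $C_p|\Lambda|^{1/2}$ for each $p$. Hence, if $b$ is deterministic and regular with $|b|\le1$,
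\begin{equation}\label{eq:moment}
\E\langle\calN\rangle_{\Lambda,V+b}\le C|\Lambda|.
\end{equation}
We will also use the smoothed density $R_U(y):=\langle\sum_{x\in\omega}q(x-y)\rangle_{\Lambda,U}$. By Fubini's theorem, Jensen's inequality and the decay of $q$, for every $\gamma\in L^2(\R^d)$,
\begin{equation}\label{eq:R}
\langle(q\star\gamma)[\omega]\rangle_{\Lambda,U}=\int\gamma R_U,\qquad\int R_U^2\le C\langle\calN\rangle_{\Lambda,U}.
\end{equation}

\section{A density wave is not pinned by the medium}\label{sec:deform}

\subsection{Setting of the proof}

Fix $h\in(0,1]$ and $L,k,\theta,\Lambda$ as in Theorem \ref{thm:response}. We abbreviate
\[
P:=P_\Lambda,\qquad\langle\cdot\rangle:=\langle\cdot\rangle_{\Lambda,V-he},\qquad m:=L^{-d}\,\E\langle e[\omega]\rangle.
\]
Let $\bn:=k/|k|^2$ and $\partial:=\bn\cdot\nabla$, so that $\partial(k\cdot x)=1$. Fix a non-zero smooth function $\chi:\R^d\to[0,1]$ with compact support in $B(0,1)$.

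We work with a scale $\ell\in[\ell_0,L/4]$, where $\ell_0$ is a large constant, and an amplitude $s\in[h,1]$. For $u\in\R^d$, let
\[
B_u:=B(u,\ell),\qquad\chi_u(x):=\chi\big((x-u)/\ell\big).
\]
If $u$ belongs to $D:=[-L+\ell,L-\ell]^d$, then $B_u\subset\Lambda_L$. The probe is $g_u:=q\star\gamma_u$, where
\[
\gamma_u(y):=-s\operatorname{Im}\Big(\frac{e^{i(k\cdot y+\theta)}}{\widehat q(k)}\Big)\one_{B(u,2\ell)}(y).
\]
Without the indicator, $g_u$ would be $-s\sin(k\cdot x+\theta)$. Since $q$ is a Schwartz function, for $u\in D$ we have
\begin{equation}\label{eq:probe}
|\gamma_u|+|\partial g_u|\le Cs\ \text{ on }\R^d,\qquad|\partial g_u+se|\le Cs/\ell\ \text{ on }B_u.
\end{equation}

\begin{proposition}\label{prop:key}
If $m\ge0$, then
\[
-\int_D\E\big[W(\gamma_u)\langle g_u[\omega]\rangle\big]du\ge s\ell^dL^d\Big(cm-C\Big(\frac1{s\ell^2}+\frac1\ell+\sqrt{\ell/L}\Big)\Big).
\]
\end{proposition}

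The proposition results from two evaluations of the second derivative of
\[
\Phi_u(t):=\E P(V-he+tg_u).
\]

\begin{lemma}[The probe is a shift of the noise]\label{lem:cm}
$\Phi_u''(0)$ exists and equals $-\E[W(\gamma_u)\langle g_u[\omega]\rangle]$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:apriori} we may differentiate under the expectation. The Cameron--Martin formula then gives
\[
\Phi_u'(t)=-\E\langle g_u[\omega]\rangle_{\Lambda,V-he+tg_u}=-\E\Big[\langle g_u[\omega]\rangle\exp\Big(tW(\gamma_u)-\frac{t^2}2\int\gamma_u^2\Big)\Big].
\]
Since $\langle g_u[\omega]\rangle\in L^2(\Pro)$, the right-hand side can be differentiated at $t=0$.
\end{proof}

\begin{lemma}[Sliding has an elastic cost]\label{lem:slide}
For every $u\in D$,
\[
\Phi_u''(0)\ge-\E\big\langle(2\chi_u\partial g_u+h\chi_u^2e)[\omega]\big\rangle-\calE(u),
\]
where $\calE\ge0$ satisfies $\int_D\calE(u)du\le C(\ell^{-2}+s\ell^{-1})\ell^dL^d$.
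\end{lemma}

Lemma \ref{lem:slide} is proved in the next three subsections. We first deduce the proposition.

\begin{proof}[Proof of Proposition \ref{prop:key}]
By \eqref{eq:probe},
\[
-(2\chi_u\partial g_u+h\chi_u^2e)\ge(2s\chi_u-h\chi_u^2)e-Cs\ell^{-1}\one_{B_u}.
\]
The weight $2s\chi_u(x)-h\chi_u(x)^2$ is non-negative. Its integral over $u\in\R^d$ is a number $I$ that does not depend on $x$, and $cs\ell^d\le I\le Cs\ell^d$ because $h\le s$. Its integral over $u\in D$ lies in $[0,I]$, and equals $I$ if $x\in[-L+2\ell,L-2\ell]^d$.

The rest of $\Lambda_L$ meets at most $C\ell L^{d-1}$ cells. By Cauchy--Schwarz and \eqref{eq:moment}, the mean number of particles there is at most $CL^d\sqrt{\ell/L}$. Also $\E\langle|\omega|\rangle\le CL^d$. Therefore
\[
-\int_D\E\big\langle(2\chi_u\partial g_u+h\chi_u^2e)[\omega]\big\rangle du\ge IL^dm-Cs\ell^dL^d\big(\ell^{-1}+\sqrt{\ell/L}\big).
\]
We conclude with Lemmas \ref{lem:cm} and \ref{lem:slide}.
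\end{proof}

\subsection{Transport of the white noise}\label{ssec:transport}

Fix $u\in D$ and write $g:=g_u$. For $|t|\le1$, let
\[
T_tx:=x+t\chi_u(x)\bn,\qquad J_t:=\det DT_t=1+t\,\partial\chi_u.
\]
We choose $\ell_0$ so large that $\chi_u\bn$ is $\frac12$-Lipschitz. Then $T_t$ is a diffeomorphism of $\R^d$ that fixes every point outside $B_u$, and so it preserves $B_u$ and $\Lambda$.

The map $\varphi\mapsto(\varphi\circ T_t)J_t^{1/2}$ is an isometry of $L^2(\R^d)$. Hence
\[
W_t(\varphi):=W\big((\varphi\circ T_t)J_t^{1/2}\big)
\]
is a white noise, and $V_t:=q\star W_t$ has the law of $V$. In the deformed coordinates,
\begin{equation}\label{eq:Vt}
V_t(T_tx)=\int q(T_tx-T_ty)J_t(y)^{1/2}dW_y.
\end{equation}
This is the coupling of \cite[Section 3.3]{DRRV}. We need the two combinations
\[
Y_t:=\tfrac12\big(V_t\circ T_t+V_{-t}\circ T_{-t}\big)-V,\qquad Z_t:=\tfrac12\big((\partial V_t)\circ T_t-(\partial V_{-t})\circ T_{-t}\big).
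\]
Let $w_u(z):=(1+\operatorname{dist}(z,B_u))^{-d-1}$, and note that $\int_{\R^d}w_u(z)du\le C\ell^d$.

\begin{claim}\label{cl:noise}
For all $z\in\Z^d$ and $|t|\le1$,
\[
\Big\|\sup_{C_z}|Y_t|\Big\|_2\le Ct^2\ell^{-2}w_u(z),\qquad\Big\|\sup_{C_z}|Z_t|\Big\|_2\le C|t|\ell^{-1}w_u(z).
\]
\end{claim}

\begin{proof}
Let $K_t(x,y)$ be the kernel in \eqref{eq:Vt}. We have
\[
T_tx-T_ty=x-y+t(\chi_u(x)-\chi_u(y))\bn.
\]
This vector has norm at least $|x-y|/2$, and its $t$-derivative has norm at most $C|x-y|/\ell$. The functions $J_t(y)$ and $DT_t(x)$ are affine in $t$, with slopes of order $1/\ell$. Moreover $K_t(x,y)$ and $\nabla_xK_t(x,y)$ do not depend on $t$ if $x,y\notin B_u$. Since $q$ is a Schwartz function, we get for $i\in\{1,2\}$
\[
\Big|\frac{d^i}{dt^i}K_t(x,y)\Big|+\Big|\frac{d^i}{dt^i}\nabla_xK_t(x,y)\Big|\le\frac{C\ell^{-i}}{(1+|x-y|)^{2d+2}}\big(\one_{B_u}(x)+\one_{B_u}(y)\big).
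\]
For $x\in C_z$, the norm of the right-hand side in $L^2(dy)$ is at most $C\ell^{-i}w_u(z)$.

The kernel of $Y_t$ is $\frac12(K_t+K_{-t})-K_0$. The first bound thus follows from Taylor's formula with $i=2$ and Lemma \ref{lem:sup}. The kernel of $Z_t$ is $\frac12(K_t-K_{-t})$ with $q$ replaced by $\partial q$, and we use $i=1$.
\end{proof}

We now explain how a motion of the particles gives a lower bound on $\Phi_u$. Suppose that, for each relevant particle number $N$, we have an injective Lipschitz map $S_t:\Lambda^N\to\Lambda^N$ that commutes with permutations and has Jacobian $\calJ_t>0$. On the set $\{H<\infty\}$, define $\calH_0(\omega):=H(\omega)+(V-he)[\omega]$ and
\[
\calH_t(\omega):=H(S_t\omega)+(V_t-he+tg)[S_t\omega]-\beta^{-1}\log\calJ_t(\omega).
\]
A change of variables gives $P(V_t-he+tg)\ge\beta^{-1}\log\int_{H<\infty}e^{-\beta\calH_t}d\lambda_\Lambda$. Adding this to the same bound for $-t$ and using Cauchy--Schwarz,
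\[
\frac12\sum_\pm P(V_{\pm t}-he\pm tg)\ge P(V-he)+\frac1\beta\log\langle e^{-\beta\calG_t}\rangle,\qquad\calG_t:=\frac{\calH_t+\calH_{-t}}2-\calH_0.
\]
The fields $V_{\pm t}$ have the law of $V$. Taking expectations and applying Jensen's inequality, we obtain
\begin{equation}\label{eq:var}
\frac{\Phi_u(t)+\Phi_u(-t)}2-\Phi_u(0)\ge-\E\langle\calG_t\rangle.
\end{equation}
The left-hand side is $\frac12t^2\Phi_u''(0)+o(t^2)$. It remains to choose $S_t$ and to bound $\calG_t$ from above. Below, the constant in a term $O(t^4)$ may depend on all parameters other than $t$, $\omega$ and $W$.

\subsection{Proof of Lemma \ref{lem:slide} for soft potentials}\label{ssec:soft}

Let $S_t$ apply $T_t$ to every particle. Then $\calG_t$ is a sum of four terms.
\begin{itemize}
\item \emph{Interaction.} We apply the regularity condition of Assumption \ref{ass} to $x-y$ and $t(\chi_u(x)-\chi_u(y))\bn$. It shows that this term is at most
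\[
Ct^2\ell^{-2}\sum_{x\in\omega\cap B_u}\ \sum_{y\in\omega\setminus\{x\}}\psi(x-y).
\]
\item \emph{Jacobian.} This term is $-\frac1{2\beta}\sum_{x\in\omega}\log(1-t^2(\partial\chi_u(x))^2)\le Ct^2\ell^{-2}|\omega\cap B_u|$.
\item \emph{Disorder.} This term is $Y_t[\omega]$. By Claim \ref{cl:noise} and Cauchy--Schwarz,
\[
\E\langle|Y_t[\omega]|\rangle\le Ct^2\ell^{-2}\sum_{z\in\Lambda\cap\Z^d}w_u(z)\|\langle n_z\rangle\|_2.
\]
\item \emph{Deterministic potentials.} Particles outside $B_u$ do not contribute, and $\partial^2e=-e$ on $B_u$. By Taylor's formula this term is $t^2(\chi_u\partial g+\frac12h\chi_u^2e)[\omega]+O(t^4)|\omega|$.
\end{itemize}
We insert these bounds in \eqref{eq:var}, divide by $t^2/2$ and let $t\to0$. This gives the inequality of the lemma with
\[
\calE(u):=C\ell^{-2}\bigg(\E\Big\langle\sum_{x\in\omega\cap B_u}\Big(1+\sum_{y\in\omega\setminus\{x\}}\psi(x-y)\Big)\Big\rangle+\sum_{z\in\Lambda\cap\Z^d}w_u(z)\|\langle n_z\rangle\|_2\bigg).
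\]
By Cauchy--Schwarz and \eqref{eq:moment},
\[
\int_D\calE(u)du\le C\ell^{d-2}\big(\E\langle\calN\rangle+L^{d/2}(\E\langle\calN\rangle)^{1/2}\big)\le C\ell^{d-2}L^d.\qquad\qed
\]

\subsection{Proof of Lemma \ref{lem:slide} for hard spheres}

For $r>0$, join two particles if their distance is at most $1+r$, and let $\calC_x^r$ be the cluster of $x\in\omega$ in this graph. Let $\eps\in(0,\frac12)$ and $\Delta_x:=\operatorname{diam}\calC_x^{2\eps}$.

\begin{claim}\label{cl:cluster}
If $\eps$ is a small enough constant, then for every $p\ge1$ and $z\in\Z^d$,
\[
\E\Big\langle\sum_{x\in\omega\cap C_z}(1+\Delta_x)^p\Big\rangle\le C_p.
\]
\end{claim}

\begin{proof}
Removing particles cannot create an overlap. So the correlation function of $\langle\cdot\rangle$ at $(x_0,\dots,x_n)$ is at most $\prod_ie^{\beta(\mu+1-V(x_i))}$, and it vanishes unless the points are at mutual distances at least $1$. For such points, the decay of $q$ gives $\operatorname{Var}(\sum_iV(x_i))\le C(n+1)$. The expectation of the correlation function is therefore at most $C^{n+1}$.

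The shell $\{1\le|x|\le1+2\eps\}$ has volume at most $C\eps$. Thus, in the graph with $r=2\eps$, the mean number of self-avoiding paths of $n$ steps starting in $C_z$ is at most $C^{n+1}(C\eps)^n$. This is at most $C2^{-n}$ if $\eps$ is small. If $\Delta_x>4n$, such a path starts at $x$.
\end{proof}

Fix such an $\eps$. Since $n_z\le C$, Jensen's inequality shows that $\langle\sum_{x\in\omega\cap C_z}(1+\Delta_x)^p\rangle$ is also bounded in $L^2(\Pro)$.

\medskip

\textbf{Construction of $S_t$.} For $x\in\omega$, let
\[
\tau_x:=\frac1\eps\int_\eps^{2\eps}\min_{y\in\calC_x^r}\chi_u(y)\,dr,
\]
and let $S_t$ move each particle $x$ to $x+t\tau_x\bn$. We have
\begin{equation}\label{eq:tau}
0\le\tau_x\le\chi_u(x),\qquad a_x:=\tau_x-\chi_u(x)\ \text{ satisfies }\ |a_x|\le C\ell^{-1}\Delta_x\one_{B_u}(x).
\end{equation}
In particular the particles stay in $\Lambda$.

If one of $N$ particles is moved by a distance $\delta$, the graph changes only for a set of values of $r$ of measure at most $2N\delta$. So each $\tau_x$ is a Lipschitz function on $\Lambda^N$. Only finitely many values of $N$ are compatible with the hard core. Hence, for $|t|$ small enough (depending on $L$), $S_t$ is injective and has positive Jacobian for all of them. It also respects the hard core: two particles at distance at most $1+\eps$ have the same $\tau$, and the other distances change by less than $\eps$.

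Consider now a configuration without overlaps and with no pair at distance exactly $1+2\eps$. Locally, $\tau_x$ depends only on the positions of the particles of $\calC_x^{2\eps}$, and there are at most $C(1+\Delta_x)^d$ of them. Move one of them by a small distance $\delta$. It has a bounded number of neighbours, so the graph changes for a set of $r$ of measure at most $C\delta$. For those $r$, the minimum in the definition of $\tau_x$ changes by at most $C(\Delta_x+\delta)/\ell$. For the other values of $r$, it changes by at most $C\delta/\ell$. Therefore the differential $A$ of the map $(x_i)_i\mapsto(\tau_{x_i}\bn)_i$ satisfies, almost everywhere on $\{H<\infty\}$,
\begin{equation}\label{eq:HS}
\|A\|_{\rm HS}^2\le C\ell^{-2}\sum_{x\in\omega\cap B_u}(1+\Delta_x)^{d+2}.
\end{equation}

\medskip

\textbf{The bound on $\calG_t$.} We go through the same four terms.
\begin{itemize}
\item \emph{Interaction.} This term is zero.
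\item \emph{Jacobian.} This term is $-\frac1{2\beta}\log\det(\mathrm{Id}-t^2A^2)\le\frac{t^2}{2\beta}\|A\|_{\rm HS}^2+O(t^4)$. By \eqref{eq:HS} and Claim \ref{cl:cluster}, its mean is at most $Ct^2\ell^{-2}\sum_zw_u(z)+O(t^4)$, where $z$ ranges over $\Lambda\cap\Z^d$.
\item \emph{Disorder.} Since $x\pm t\tau_x\bn=T_{\pm t}x\pm ta_x\bn$, Taylor's formula bounds the contribution of the particle $x$ by
\[
|Y_t(x)|+|ta_xZ_t(x)|+t^2a_x^2\max_\pm\sup_{B(x,1)}|\partial^2V_{\pm t}|.
\]
We use \eqref{eq:tau}, Claim \ref{cl:noise}, Lemma \ref{lem:sup} for $\partial^2V_{\pm t}$, and Cauchy--Schwarz in each cell. By Claim \ref{cl:cluster}, the mean of this term is at most $Ct^2\ell^{-2}\sum_zw_u(z)$.
\item \emph{Deterministic potentials.} This term is $t^2\sum_{x\in\omega}(\tau_x\partial g(x)+\frac12h\tau_x^2e(x))+O(t^4)$. By \eqref{eq:probe}, \eqref{eq:tau} and Claim \ref{cl:cluster}, replacing $\tau_x$ by $\chi_u(x)$ changes its mean by at most $Ct^2s\ell^{-1}\sum_zw_u(z)$.
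\end{itemize}
Letting $t\to0$ in \eqref{eq:var} proves the lemma with $\calE(u):=C(\ell^{-2}+s\ell^{-1})\sum_{z\in\Lambda\cap\Z^d}w_u(z)$. \qed

\section{The response to a periodic potential}\label{sec:response}

In this section we prove Theorem \ref{thm:response}. We keep the notation of Section \ref{sec:deform} and may assume that $m\ge0$. Let $R:=R_{V-he}$. By \eqref{eq:moment}, \eqref{eq:R} and Cauchy--Schwarz,
\begin{equation}\label{eq:Rmean}
L^{-d}\int_{\Lambda_{2L}}\|R(y)\|_2\,dy\le C.
\end{equation}
Recall that $\gamma_u$ depends on $\ell$ and $s$, and define
\[
X_{\ell,s}(y):=\sup_{u\in\R^d}\big|\E[W(\gamma_u)R(y)]\big|.
\]
By \eqref{eq:R} and \eqref{eq:probe},
\[
\big|\E[W(\gamma_u)\langle g_u[\omega]\rangle]\big|\le Cs\int_{B(u,2\ell)}X_{\ell,s}(y)dy.
\]
We integrate over $u\in D$ and apply Proposition \ref{prop:key}. For all $\ell\in[\ell_0,L/4]$ and $s\in[h,1]$, this gives
\begin{equation}\label{eq:master}
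m\le C\Big(\frac1{s\ell^2}+\frac1\ell+\sqrt{\ell/L}+L^{-d}\int_{\Lambda_{2L}}X_{\ell,s}(y)dy\Big).
\end{equation}
The choices of $\ell$ and $s$ below are admissible once $h_0$ is small, because $L\ge h^{-2}$.

\medskip

\textbf{The case $d\le3$.} We have $\|W(\gamma_u)\|_2\le Cs\ell^{d/2}$. By \eqref{eq:Rmean}, the last term of \eqref{eq:master} is at most $Cs\ell^{d/2}$. Take $s:=h$ and $\ell:=h^{-4/(4+d)}$. Then
\[
\frac1{s\ell^2}=s\ell^{d/2}=\varrho(h),\qquad\frac1\ell\le\varrho(h),\qquad\sqrt{\ell/L}\le h^{(2+d)/(4+d)}\le\varrho(h).
\]
Hence $m\le C\varrho(h)$.

\medskip

\textbf{The case $d=4$.} Let $n:=\lfloor\log_{16}(1/h)\rfloor$. For $n<j\le2n$, set
\[
\ell_j:=2^j,\qquad s_j:=n^{1/4}4^{-j}.
\]
Then $s_j\in[h,1]$ and $\ell_j\le h^{-1/2}$. Let $\gamma^j$ be the function $\gamma_u$ with parameters $(\ell_j,s_j)$ and an arbitrary center $u=u_j$. By \eqref{eq:probe},
\[
\Big|\int\gamma^i\gamma^j\Big|\le Cs_is_j\min(\ell_i,\ell_j)^4=Cn^{1/2}4^{-|i-j|}.
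\]
Consequently $\|\sum_j\pm W(\gamma^j)\|_2\le Cn^{3/4}$ for every choice of signs and centers. For fixed $y$, we optimize over these choices and use Cauchy--Schwarz to find
\[
\sum_{j=n+1}^{2n}X_{\ell_j,s_j}(y)\le Cn^{3/4}\|R(y)\|_2.
\]
We now average \eqref{eq:master} over $j$. Since $s_j\ell_j^2=n^{1/4}$, we obtain from \eqref{eq:Rmean} that
\[
m\le C\big(n^{-1/4}+2^{-n}+h^{3/4}\big)\le C\varrho(h).\qquad\qed
\]

\section{Absence of Bragg peaks in all Gibbs measures}\label{sec:gibbs}

We now prove Theorem \ref{thm:main}. In this section $\beta=\infty$ is allowed for soft potentials. The idea is that a density wave in any Gibbs measure would make the pressure respond linearly to $he$, which Theorem \ref{thm:response} excludes.

Let $L$ be large and $h:=L^{-\kappa/8}$. Then $L\ge h^{-2}$ and
\begin{equation}\label{eq:errors}
L^{d-1/4}\le L^{d-\kappa/4}=h^2L^d\le h\varrho(h)L^d.
\end{equation}
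Let $\mathcal S_L$ be an $L^{-2}$-dense subset of $\calK\times[0,2\pi]$ with at most $CL^{2d+2}$ points. We write $P_M:=P_{\Lambda_M}$.

\subsection{Free boundary conditions}

\begin{lemma}\label{lem:free}
There are deterministic sets $G_L\subset\{L+1,\dots,2L\}$ with $|G_L|\ge L/2$ such that the following holds almost surely. For all large $L$ we have $\|V\|_{\Lambda_{2L}}^2\le CL^d$ and, for all $M\in G_L$ and $(k,\theta)\in\mathcal S_L$,
\[
P_M(V-he)-P_{M-1}(V)\le Ch\varrho(h)L^d.
\]
\end{lemma}

\begin{proof}
The bound on $V$ follows from the ergodic theorem and Lemma \ref{lem:sup}. By \eqref{eq:jensen} and Theorem \ref{thm:response}, for $L\le M\le2L$,
\[
\E P_M(V-he)-\E P_M(V)\le h\,\E\langle e[\omega]\rangle_{\Lambda_M,V-he}\le Ch\varrho(h)L^d.
\]
The constant does not depend on $\beta$. By dominated convergence, the bound on the left-hand side extends to $\beta=\infty$.

The sequence $\E P_M(V)$ is non-decreasing and lies in $[0,CL^d]$ for $M\le2L$. So $\E P_M(V)-\E P_{M-1}(V)\le CL^{d-1}$ for at least half of the integers $M\in(L,2L]$. Let $G_L$ be the set of these integers.

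By Lemma \ref{lem:conc}, each of the variables $P_M(V-he)$ and $P_{M-1}(V)$ deviates from its mean by more than $L^{d-1/4}$ with probability at most $C_pL^{-p/4}$, for every $p$. There are at most $CL^{2d+3}$ such variables. The Borel--Cantelli lemma and \eqref{eq:errors} complete the proof.
\end{proof}

\subsection{Tempered boundary conditions}

For a configuration $\omega$ and $M\in\N$, define a regular function $b_M$ on $\Lambda_M$ by
\[
b_M(x):=C\sum_{z'\in\Z^d\setminus\Lambda_M}\zeta(z-z')n_{z'}\qquad\text{for }x\in C_z.
\]
By the decay condition, we can choose the constant so that
\begin{equation}\label{eq:bM}
U^\omega_{\Lambda_M}\ge-b_M\ \text{ on }\Lambda_M,\qquad U^\omega_{\Lambda_M}\le b_M\ \text{ on }\Lambda_{M-1}.
\end{equation}
This is also true for hard spheres. We say that $M\in G_L$ is \emph{quiet} for $\omega$ if $\|b_M\|_{\Lambda_M}^2\le L^{d-\kappa/2}$. This property depends only on $\omega\setminus\Lambda_M$.

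\begin{lemma}\label{lem:quiet}
If $\omega$ is tempered, then for all large $L$ some $M\in G_L$ is quiet for $\omega$.
\end{lemma}

\begin{proof}
Since $\zeta$ is summable, Cauchy--Schwarz gives
\[
\|b_M\|_{\Lambda_M}^2\le C\sum_{z'\notin\Lambda_M}n_{z'}^2\sum_{z\in\Lambda_M}\zeta(z-z').
\]
If $z'\in\Lambda_i\setminus\Lambda_{i-1}$ with $M<i\le4L$, the inner sum is at most $C(i-M)^{-\kappa}$. As $\kappa<1$, the average over $M\in(L,2L]$ of the contribution of all $z'\in\Lambda_{4L}$ is at most $C\Theta(\omega)L^{d-\kappa}$.

If $z'\notin\Lambda_{4L}$, the inner sum is at most $CL^d|z'|^{-d-\kappa}$. Summing over dyadic shells, these terms also contribute at most $C\Theta(\omega)L^{d-\kappa}$. Since $|G_L|\ge L/2$, some $M\in G_L$ satisfies $\|b_M\|^2_{\Lambda_M}\le C\Theta(\omega)L^{d-\kappa}$.
\end{proof}

\subsection{Proof of the theorem}

Fix a realization of $V$ that satisfies Lemma \ref{lem:free}, and let $L$ be large. Let $M\in G_L$ be quiet for $\omega$, and write $U^\omega:=U^\omega_{\Lambda_M}$. By monotonicity, \eqref{eq:bM} and Lemma \ref{lem:apriori},
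\begin{align*}
P_M(V+U^\omega-he)&\le P_M(V-b_M-he)\le P_M(V-he)+CL^{d-\kappa/4},\\
P_M(V+U^\omega)&\ge P_{M-1}(V+b_M)\ge P_{M-1}(V)-CL^{d-\kappa/4}.
\end{align*}
By Lemma \ref{lem:free} and \eqref{eq:errors}, there is a constant $C_1$ such that, for all $(k,\theta)\in\mathcal S_L$,
\begin{equation}\label{eq:gap}
P_M(V+U^\omega-he)-P_M(V+U^\omega)\le C_1h\varrho(h)L^d.
\end{equation}

Let $\nu$ be a Gibbs measure, and suppose first that $\beta<\infty$. The left-hand side of \eqref{eq:gap} equals $\beta^{-1}\log\nu(\exp(\beta he[\omega])\mid\omega\setminus\Lambda_M)$. By Markov's inequality,
\[
\nu\big(M\text{ is quiet and }e[\omega]>2C_1\varrho(h)L^d\big)\le\exp(-\beta C_1h\varrho(h)L^d)\le\exp(-cL^{d-1/4}).
\]
This is summable over $L$, $M$ and $(k,\theta)\in\mathcal S_L$. By the Borel--Cantelli lemma and Lemma \ref{lem:quiet}, for $\nu$-almost every $\omega$ and all large $L$,
\begin{equation}\label{eq:final}
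e[\omega]\le2C_1\varrho(h)L^d\qquad\text{for all }(k,\theta)\in\mathcal S_L.
\end{equation}

Suppose now that $\beta=\infty$ and that $\omega$ is a ground state. Then $\omega\cap\Lambda_M$ attains the infimum that defines $P_M(V+U^\omega)$, and it is a competitor for $P_M(V+U^\omega-he)$. So $he[\omega]$ is at most the left-hand side of \eqref{eq:gap}, and \eqref{eq:final} holds again.

Finally, $|\widehat\rho_L(k)|=L^{-d}\max_\theta e[\omega]$. Replacing $(k,\theta)$ by a nearest point of $\mathcal S_L$ changes $e$ by at most $C/L$, and $|\omega\cap\Lambda_L|\le C\Theta(\omega)^{1/2}L^d$. Hence $\sup_{k\in\calK}|\widehat\rho_L(k)|\le3C_1\varrho(h)$ for all large $L$. \qed

\section{Quantum particles}\label{sec:quantum}

Let $\phi$ be soft. We work on the bosonic or fermionic Fock space over $L^2(\Lambda)$, where functions of $\omega$ act by multiplication. Let $K(\Psi):=\sum_i\int|\nabla_i\Psi|^2$ be the kinetic energy, with Dirichlet boundary conditions. For regular $U$, let $\mathbb H_U$ be the form sum $K+H+U[\,\cdot\,]$. By \eqref{eq:coercive} and the bound $H\le C\calN$, its form domain is that of $K+\calN$. We set
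\[
P_\Lambda(U):=\beta^{-1}\log\operatorname{tr}e^{-\beta\mathbb H_U},
\]
and $\langle\cdot\rangle_{\Lambda,U}$ now denotes the corresponding Gibbs state. By the Gibbs variational principle, this state maximizes $\beta^{-1}\times(\text{entropy})-(\text{energy})$, and the maximum is $P_\Lambda(U)$.

\begin{proof}[Proof of Theorem \ref{thm:quantum}]
The classical nature of the particles was used only in Lemma \ref{lem:apriori} and in the change of variables leading to \eqref{eq:var}. We replace these two steps.

\medskip

\textbf{A priori bounds.} By \eqref{eq:coercive},
\[
\mathbb H_U\ge\big(\tfrac12K+a\calN\big)+\big(\tfrac12K+|\omega|\big)-C(|\Lambda|+\|U\|_\Lambda^2).
\]
The ideal gas with Hamiltonian $\frac12K+|\omega|$ has pressure at most $C|\Lambda|$ for $\beta\ge\beta_0$. We apply the variational principle for this gas to the state $\langle\cdot\rangle_{\Lambda,U}$ and obtain
\[
P_\Lambda(U)+\langle\tfrac12K+a\calN\rangle_{\Lambda,U}\le C(|\Lambda|+\|U\|_\Lambda^2).
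\]
The vacuum gives $P_\Lambda(U)\ge0$. Thus Lemma \ref{lem:apriori}, \eqref{eq:moment}, \eqref{eq:R} and Lemma \ref{lem:cm} hold as before, and moreover $\E\langle K\rangle\le CL^d$.

\medskip

\textbf{Deformation.} Define a unitary operator $\Gamma_t$ by
\[
(\Gamma_t\Psi)(T_tx_1,\dots,T_tx_N):=\Psi(x_1,\dots,x_N)\prod_iJ_t(x_i)^{-1/2}.
\]
The decay and regularity conditions give $\psi(T_tx-T_ty)\le C\psi(x-y)$, so $\Gamma_t$ preserves the form domain. Conjugation by $\Gamma_{\pm t}$ does not change the entropy of $\langle\cdot\rangle$. We use the two conjugated states as trial states for the potentials $V_{\pm t}-he\pm tg$. This yields \eqref{eq:var}, where the interaction, disorder and deterministic terms are those of Section \ref{ssec:soft} and the Jacobian term is replaced by the change in kinetic energy. Now
\[
K(\Gamma_t\Psi)=\sum_i\int\Big|DT_t(x_i)^{-\top}\Big(\nabla_i\Psi-\tfrac12\Psi\,\nabla\log J_t(x_i)\Big)\Big|^2.
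\]
The integrand is a quadratic form in $(\Psi,\nabla_i\Psi)$. Its coefficients do not depend on $t$ when $x_i\notin B_u$, and their second $t$-derivatives are bounded by $C\ell^{-2}$. Therefore
\[
\frac{K(\Gamma_t\Psi)+K(\Gamma_{-t}\Psi)}2-K(\Psi)\le Ct^2\ell^{-2}\sum_i\int\one_{B_u}(x_i)\big(|\nabla_i\Psi|^2+|\Psi|^2\big).
\]
This adds at most $C\ell^{d-2}\,\E\langle K+|\omega|\rangle\le C\ell^{d-2}L^d$ to $\int_D\calE(u)du$. Lemma \ref{lem:slide} follows. The proofs of Proposition \ref{prop:key} and of Section \ref{sec:response} then apply without change.
\end{proof}

\appendix

\section{Two properties of Gaussian fields}

\begin{lemma}\label{lem:sup}
Let $Y(x)=\int K(x,y)dW_y$ be a $C^1$ field on a cube $Q$ of side between $1$ and $3$. Suppose that $K(x,\cdot)$ and $\nabla_xK(x,\cdot)$ have $L^2$-norm at most $A$ for all $x\in Q$. Then $\|\sup_Q|Y|\|_p\le C_pA$ for all $p\ge1$.
\end{lemma}

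\begin{proof}
We may assume that $p>d$. Morrey's inequality gives $\sup_Q|Y|^p\le C_p\int_Q(|Y|^p+|\nabla Y|^p)$. The variable $Y(x)$ and the components of $\nabla Y(x)$ are centered Gaussians with variance at most $A^2$. Now take expectations.
\end{proof}

\begin{lemma}\label{lem:conc}
Let $b$ be deterministic and regular, with $|b|\le1$. For every $p\ge2$,
\[
\|P_\Lambda(V+b)-\E P_\Lambda(V+b)\|_p\le C_p|\Lambda|^{1/2}.
\]
In the soft case this also holds for $\beta=\infty$.
\end{lemma}

\begin{proof}
We use the interpolation of Maurey and Pisier \cite{Pis}. Let $V'$ be an independent copy of $V$ and let $U_\alpha:=V\cos\alpha+V'\sin\alpha$. The derivative $\dot U_\alpha$ is independent of $U_\alpha$, and both have the law of $V$. Given $U_\alpha$, the variable
\[
\frac d{d\alpha}P_\Lambda(U_\alpha+b)=-\langle\dot U_\alpha[\omega]\rangle_{\Lambda,U_\alpha+b}
\]
is centered Gaussian with variance $\int R_{U_\alpha+b}^2$. By \eqref{eq:R} and Lemma \ref{lem:apriori}, this variance is at most $C(|\Lambda|+\|U_\alpha\|_\Lambda^2)$. So the derivative has $L^p$-norm at most $C_p|\Lambda|^{1/2}$.

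Integrating over $\alpha\in[0,\pi/2]$ gives $\|P_\Lambda(V+b)-P_\Lambda(V'+b)\|_p\le C_p|\Lambda|^{1/2}$, and Jensen's inequality yields the lemma. The case $\beta=\infty$ follows by dominated convergence.
\end{proof}

\end{document}
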